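\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\ue}{u^{\eps}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
\textbf{KPZ LIMIT FOR THE TRAVELLING FRONTS OF A REACTION-DIFFUSION EQUATION
DRIVEN BY A WIENER PROCESS}
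\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\footnotesize We derive the Kardar--Parisi--Zhang equation from a two-dimensional
reaction-diffusion equation with a weak noise, additive or multiplicative, which is white in time
and correlated in space. The result applies to spectrally stable planar waves of systems with equal
diffusivities, in particular to the Allen--Cahn equation in an external field and to the Nagumo
equation. The convergence is uniform and has an algebraic rate. We obtain it by adding three
correctors to the Cole--Hopf transform of the position of the front and estimating the remainder.
\end{abstract}

\section{Introduction}

\noindent The object of this paper is the stochastic reaction-diffusion system
\begin{equation}\label{rd}
\begin{aligned}
&\dd\ue=\big(\Delta\ue+f(\ue)\big)\dd t+\eps\, g(\ue)\circ Q\dd W_t,\\
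&\ue(0,x,y)=\Phi\big(x-\theta^\eps_{\rm in}(y)\big),\qquad t\ge0,\ x\in\R,\
y\in\T_\eps:=\R/\eps^{-2}\Z .
\end{aligned}
\end{equation}
The unknown takes its values in $\R^n$, $W$ is a cylindrical Wiener process on
$L^2(\R\times\T_\eps)$, and $Q$ is the convolution with a fixed smooth kernel. The function $\Phi$
is the profile of a stable wave $\Phi(x-ct)$ of the equation without noise. We describe the front
over distances of order $\eps^{-2}$ and times of order $\eps^{-4}$. As $\eps\to0$, its position,
seen from a frame moving at a suitable constant speed, converges to the solution of the
Kardar--Parisi--Zhang (KPZ) equation
\begin{equation}\label{kpz}
\partial_t\sh=\partial_y^2\sh+\frac c2(\partial_y\sh)^2+\bar\sigma\,\xi ,
\end{equation}
where $\xi$ is a space-time white noise and $\bar\sigma$ is an explicit constant.\medskip

\noindent When $g=0$, such a wave models the invasion of one phase, chemical state or population by
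another. Its stability goes back to Fife and McLeod \cite{FM} in dimension one, and is studied in
\cite{Kap} in higher dimension. Roquejoffre and Roussier-Michon \cite{RR} show that a corrugated
bistable front is governed for large times by \eqref{kpz} with $\bar\sigma=0$. Equation \eqref{kpz}
was proposed in \cite{KPZ} as the universal law of a randomly growing interface, and noisy
reaction-diffusion fronts are among the standard systems to which it is expected to apply. We refer
to Tripathy and van Saarloos \cite{TvS} for this prediction, and to Rocco, Ram\'{\i}rez-Piscina and
Casademunt \cite{RRC} for a formal reduction to an interface equation. To our knowledge, the
prediction had not been proved for any reaction-diffusion equation.\medskip

\noindent The rigorous results on noisy fronts concern other regimes. In dimension one, the position
of the front is a real-valued process, see \cite{Fun,BDP,Sta}. Van den Bosch and Hupkes \cite{vdBH}
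prove the stability of planar waves over long times on a cylinder of fixed width, where a single
phase still suffices. Sharp interface limits, such as those of Lions and Souganidis \cite{LS} and of
Xu and Zhou \cite{XZ}, lead to stochastic curvature flows. There the noise is smoothed in time and
varies slowly compared with the width of the front, and the limit is not a singular equation.\medskip

\noindent The KPZ equation, for its part, has been derived from particle systems by Bertini and
Giacomin \cite{BG} and Dembo and Tsai \cite{DT}, and from growth models by Hairer and Quastel
\cite{HQ}, Adhikari and Chatterjee \cite{AC} and Yang \cite{Yang}, among others. The closest result
to ours is due to Gerasimovi\v{c}s, Hairer and Matetski \cite{GHM}, who use regularity structures to
treat a curve moving by forced mean curvature in a weak random environment. In these models the
interface is given from the start. In \eqref{rd}, it has to be extracted from a field in two
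dimensions. It fluctuates on the scale of its own width, and it interacts with infinitely many
internal modes which the noise excites. After rescaling, this interaction has size
$\eps^{-2}$.\medskip

\noindent We follow the strategy used by Debussche, De Moor and Vovelle \cite{DDV} for the diffusion
limit of a radiative transfer equation with a Wiener forcing. They continue the Hilbert expansion
beyond the order which identifies the limit, use the fast relaxation semigroup to build a corrector
that removes the terms created by the noise, and bound the remainder by the It\^o formula. Here the
fast relaxation is that of the internal modes, and we need correctors of orders $2$, $3$ and $4$. We
write them as functions of the solution, as in the perturbed test function method \cite{PSV,DV}, and
add them to the Cole--Hopf transform of the position of the front. The use of an approximate
Cole--Hopf transform comes from \cite{DT,AC,Yang}, and that of a phase which is differentiable in
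time from \cite{Sta}.\medskip

\noindent One difficulty has no counterpart in \cite{DDV}: the slope of the front does not relax
exponentially fast. The terms of order $3$ which involve only the slope are treated by means of the
reflection symmetry, see Lemma \ref{cubic}. Those of order $4$ are treated by means of the H\"older
regularity of the front, which we recover from the Cole--Hopf transform. The proof needs neither a
comparison principle for \eqref{rd} nor any knowledge of its invariant measures.\medskip

\noindent Section \ref{sec2} contains the hypotheses and the main result, Theorem \ref{main}.
Section \ref{sec3} explains formally how \eqref{kpz} arises. In Section \ref{sec4} we construct the
moving frame and the correctors, and then estimate the remainder. Two auxiliary results are proved
in the appendices.

\section{Preliminaries and main result}\label{sec2}

\subsection{Notations and hypotheses}

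\noindent Functions on $\T_\eps$ are identified with periodic functions on $\R$, and $\T=\R/\Z$. We
write $P_t=e^{t\partial_y^2}$ and $\jb{z}=(1+z^2)^{1/2}$. The symbol $\partial^j$ stands for any
space derivative of order $j$. For a function $w$ of $(z,y)\in\R^2$, or of $y$ alone, and
$r,r'\ge0$, we set
$$
\|w\|_{m,r,r'}=\max_{j\le m}\ \sup_{z,y}\ \jb{z}^{-r}\jb{y}^{-r'}|\partial^jw(z,y)| .
$$
The pairing $(w_1,w_2)=\int_\R w_1\cdot w_2\,\dd z$ acts on the variable $z$ only. Constants never
depend on $\eps$, which is always taken small enough. For random variables $\Lambda$ and numbers
$b>0$ depending on $\eps$, we write
$$
\Lambda\prec b\qquad\text{if}\qquad \|\Lambda\|_{L^k(\Omega)}\le C_{k,\nu}\,\eps^{-\nu}b
\quad\text{for all }k<\infty,\ \nu>0,
$$
uniformly in any space-time points on which they depend. This relation is stable under products and
under maxima of $\eps^{-C}$ terms. It implies that $\PP(|\Lambda|>\eps^{-\nu}b)\to0$ for every
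$\nu>0$.

\begin{enumerate}
\item[(H1)] The maps $f,g:\R^n\to\R^n$ are smooth, and each of their derivatives has at most
polynomial growth.
\item[(H2)] The function $\Phi$ is a bounded, non-constant solution of $\Phi''+c\Phi'+f(\Phi)=0$. On
$C_0(\R)^n$, the operator $L=\partial_z^2+c\partial_z+f'(\Phi)$ has its spectrum in
$\{0\}\cup\{\mathrm{Re}\,\lambda\le-\gamma_0\}$ for some $\gamma_0>0$. The eigenvalue $0$ is
algebraically simple, with spectral projection $w\mapsto(w,\Psi)\Phi'$. The functions $\Phi'$, $\Psi$
and their derivatives decay exponentially.
\end{enumerate}
In particular $L^*\Psi=0$ and $(\Phi',\Psi)=1$. Hypothesis (H2) holds for every monotone front of a
scalar equation which connects two zeros of $f$ at which $f'<0$, see \cite{FM} and
\cite[Section 5.4]{Hen}. In that case $\Psi$ is a multiple of $e^{cz}\Phi'$.\medskip

\noindent We fix a function $\sh_{\rm in}$ on $\T$ which is H\"older continuous of every order less
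than $1/2$. The initial position of the front is
$\theta^\eps_{\rm in}=P_1[\sh_{\rm in}(\eps^2\cdot)]$.

\subsection{The random noise}

\noindent The process $W$ is defined on a stochastic basis satisfying the usual conditions.
\begin{enumerate}
\item[(H3)] We have $Qw=\rho*w$, where $\rho\in C_c^\infty(\R^2)$ and $\rho(x,-y)=\rho(x,y)$.
Moreover
\begin{equation}\label{sigmabar}
\bar\sigma:=\|\psi\|_{L^2(\R)}>0,\qquad\text{where}\quad
\psi(z')=-\int_{\R^2}\Psi(z)\cdot g(\Phi(z))\,\rho(z-z',y)\,\dd z\,\dd y .
\end{equation}
\end{enumerate}
The It\^o form of the noise in \eqref{rd} is $\eps g(\ue)Q\dd W_t+\eps^2f_1(\ue)\dd t$, with
$f_1=\frac12\|\rho\|_{L^2}^2\,g'g$. We only use that $f_1$ satisfies (H1), so the It\^o equation, for
which $f_1=0$, is covered as well.
\begin{enumerate}
\item[(H4)] The field $\ue$ is a continuous adapted mild solution of \eqref{rd}, and
$\sup_{\eps,t,x,y}\E|\ue(t,x,y)|^k$ is finite for every $k$.
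\end{enumerate}
Here are the main examples.

\emph{The Allen--Cahn equation in an external field.} Take $f(u)=u-u^3+b$ with $|b|<2/(3\sqrt3)$, and
$g=1$. Let $\dd O=(\Delta-1)O\,\dd t+Q\dd W_t$ and $O(0)=0$. The equation for $w=\ue-\eps O$ is solved
path by path, and (H4) follows from the inequality $(\partial_t-\Delta+1)w^2\le C(1+O^4)$.

\emph{The Nagumo equation with a fluctuating threshold.} Take $f(u)=u(1-u)(u-b)$ with $0<b<1$, and
$g(u)=u(1-u)$. Then $0\le\ue\le1$.

In both cases $\Psi g(\Phi)$ has a sign, so that $\bar\sigma>0$ as soon as $\int\rho\ne0$. For a
general system, (H4) holds when $f(u)+u$ and $g(u)$ are bounded together with their derivatives. This
can always be arranged by modifying $f$ and $g$ away from the range of $\Phi$.

\subsection{Properties of the linearized operator}

\noindent We move the eigenvalue $0$ to $-1$ by setting
$$
L_0w=Lw-(w,\Psi)\Phi',\qquad A=L_0+\partial_y^2 .
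$$
\begin{lemma}\label{linear}
There is $\gamma>0$ such that $e^{tL_0}$ is given by a kernel $K_t$ with
\begin{equation}\label{kernel}
\sup_z\int_\R e^{\gamma|z-z'|}\,|K_t(z,\dd z')|\le Ce^{-2\gamma t}.
\end{equation}
For all $m,r,r'$, we have $\|e^{tA}w\|_{m,r,r'}\le Ce^{-\gamma t}\|w\|_{m,r,r'}$. Finally,
\begin{equation}\label{beta}
\beta:=-(\Phi'',\Psi)=c/2 .
\end{equation}
\end{lemma}
\begin{proof} See Appendix A. \end{proof}

\subsection{Main result}

\noindent Let $\chi(b)=(e^{\beta b}-1)/\beta$, with $\chi(b)=b$ if $\beta=0$. The Cole--Hopf solution
of \eqref{kpz} on $\T$ is $\sh=\chi^{-1}(\sY)$, where $\sY$ solves the It\^o equation
\begin{equation}\label{she}
\partial_t\sY=\partial_y^2\sY+\bar\sigma(1+\beta\sY)\xi,\qquad\sY(0)=\chi(\sh_{\rm in}).
\end{equation}
For $\beta\neq0$ this is the usual definition, since $e^{\beta\sh}=1+\beta\sY$ solves the
multiplicative stochastic heat equation.

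\begin{theorem}\label{main}
Assume (H1)--(H4). There are deterministic speeds $c_\eps=c+O(\eps^2)$, independent of
$\sh_{\rm in}$, and processes $\sh^\eps$, defined on the same probability space as $\ue$, with the
following properties. Each $\sh^\eps$ has the law of the Cole--Hopf solution of \eqref{kpz} with
initial datum $\sh_{\rm in}$ and with $\bar\sigma$ given by \eqref{sigmabar}. For all $T>0$ and
$0<\alpha<1/6$,
\begin{equation}\label{mainest}
\lim_{\eps\to0}\PP\Big(\sup\big|\ue(t,x,y)-\Phi\big(x-c_\eps t-\sh^\eps(\eps^4t,\eps^2y)\big)\big|
>\eps^\alpha\Big)=0,
\end{equation}
where the supremum is taken over $0\le t\le T\eps^{-4}$, $|x-c_\eps t|\le\eps^{-4}$ and $y\in\T_\eps$.
\end{theorem}

\noindent For a scalar monotone front, each intermediate level set of $\ue$ in this window therefore
converges in law, after centring and rescaling, to the graph of $\sh$. Some restriction on $x$ is
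necessary, because an additive noise makes $\ue$ unbounded on the infinite cylinder. When $c=0$, the
limit is the additive stochastic heat equation. We do not claim that the exponent $1/6$ is optimal.

\section{Formal expansion}\label{sec3}

\noindent We drop the superscript $\eps$ and write
\begin{equation}\label{frame}
u\big(t,z+ct+\theta(t,y),y\big)=\Phi(z)+v(t,z,y),\qquad a=(v,\Psi),
\end{equation}
where the phase $\theta$ is defined by
\begin{equation}\label{phase}
\partial_t\theta=\partial_y^2\theta-a,\qquad\theta(0)=\theta^\eps_{\rm in}.
\end{equation}
Thus $v(0)=0$. We also set
$$
h=\theta-a,\qquad p=\partial_yh,\qquad q=\partial_y\theta=p+\partial_ya .
$$
Let $\tW$ be the noise seen from the moving frame:
$$
\tW_t(\varphi)=\int_0^t\!\!\int\varphi\big(x-cs-\theta(s,y),y\big)\,W(\dd s,\dd x,\dd y).
$$
For $\zeta=(z',y')\in\R\times\T_\eps$, define
\begin{equation}\label{Sigma}
\Sigma_\zeta(z,y)=g\big(\Phi(z)+v(z,y)\big)\!\!\sum_{y''\in y'+\eps^{-2}\Z}\!\!
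\rho\Big(z-z'+\int_{y''}^yq,\ y-y''\Big),\qquad\sigma_\zeta=-(\Sigma_\zeta,\Psi).
\end{equation}
In the variables $(z,y)$ the Laplacian becomes $\partial_z^2+(\partial_y-q\partial_z)^2$. The chain
rule and \eqref{phase} then give
\begin{equation}\label{eqv}
\dd v=(Av+B)\,\dd t+\eps\int\Sigma_\zeta\,\tW(\dd t,\dd\zeta),
\end{equation}
where
\begin{equation}\label{B}
B=q^2(\Phi''+\partial_z^2v)-2q\,\partial_z\partial_yv-a\,\partial_zv
+f(\Phi+v)-f(\Phi)-f'(\Phi)v+\eps^2f_1(\Phi+v).
\end{equation}
Since $(Av,\Psi)=\partial_y^2a-a$, we deduce that
\begin{equation}\label{eqh}
\dd h=\big(\partial_y^2h-(B,\Psi)\big)\dd t+\eps\int\sigma_\zeta\,\tW(\dd t,\dd\zeta).
\end{equation}
All these coefficients depend only on $X=(p,v)$. We denote by $\Sigma^0_\zeta$ and $\sigma^0_\zeta$
the values of \eqref{Sigma} at $X=0$.\medskip

\noindent Suppose that we discard $v$. By \eqref{beta}, $-(B,\Psi)$ is then $\beta p^2$ plus a
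constant. Moreover $\int_{\T_\eps}\sigma^0_\zeta\,\dd y=\psi(z')$, so at large scales the noise in
\eqref{eqh} is a white noise of amplitude $\eps\bar\sigma$. In the variables $(\eps^4t,\eps^2y)$, we
find \eqref{kpz}.\medskip

\noindent To see what has been neglected, let $\mu$ be a constant to be chosen and put
$$
Y=\chi(h-\mu t),\qquad Z=e^{\beta(h-\mu t)}=1+\beta Y .
$$
The It\^o formula gives
\begin{equation}\label{eqY}
\dd Y=\big(\partial_y^2Y+Z(V-\mu)\big)\dd t+\eps Z\int\sigma_\zeta\,\tW(\dd t,\dd\zeta),\qquad
V=-(B,\Psi)-\beta p^2+\frac{\beta\eps^2}2\int\sigma_\zeta^2\,\dd\zeta .
\end{equation}
The noise keeps $p$ and $v$ at size $\eps$. Hence $V=V_2+V_3+V_4+\cdots$, with $V_j$ of size
$\eps^j$, and none of the first three terms is negligible over a time $\eps^{-4}$. We shall replace
$Y$ by
$$
Y+Z\,(\Theta_2+\Theta_3+\Theta_4),
$$
where $\Theta_j$ is a polynomial in $X$ chosen to cancel the terms of order $j$, up to a constant, a
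derivative in $y$ and a small error. The constants make up $\mu$, and $c_\eps=c+\mu$.

\section{Convergence of $\ue$}\label{sec4}

\noindent We fix $T$ and $\alpha$, choose $\kappa>0$ with $1/6-6\kappa>\alpha$, and set
$$
t_*=T\eps^{-4},\qquad\eta=\eps^{1-\kappa},\qquad\ell=\eps^{-1/6}.
$$
Note that $\ell^5\eta\le1$.

\subsection{Construction of the moving frame}

\begin{proposition}\label{rough}
Problem \eqref{frame}--\eqref{phase} has a unique global adapted solution. Almost surely, $\theta$
and $v$ are smooth in space, $\theta$ is $C^1$ in time, and the space derivatives of $v$ are
continuous and $O(\jb z^\nu)$ for every $\nu>0$, locally uniformly in time. Let $\tau_0$ be the
minimum of $t_*$ and of the first time at which $\sup_y|q|=1$. Then, for all $j\ge0$ and $\nu>0$,
\begin{equation}\label{roughest}
\sup_{z,y}\ \jb z^{-\nu}\|\partial^jv(\cdot,z,y)\|_{C^{1/4}([0,\tau_0])}\prec1,\qquad
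\sup_{t\le\tau_0,\,y}\big(|\partial^jq|+|\partial^j\partial_t\theta|\big)\prec1 .
\end{equation}
\end{proposition}
\begin{proof} See Appendix B. \end{proof}

\noindent The change of variables which defines $\tW$ is adapted and preserves the Lebesgue measure.
By L\'evy's theorem, $\tW$ is a cylindrical Wiener process. Since $\theta$ has finite variation, no
It\^o correction arises in \eqref{frame}. Equations \eqref{eqv}, \eqref{eqh} and \eqref{eqY} are thus
justified.

\subsection{The limiting equation}

\noindent We use the following classical facts. Equation \eqref{she} has a unique mild solution, and
its H\"older norm of some positive order on $[0,T]\times\T$ has moments of all orders \cite{Wal}.
Almost surely, $1+\beta\sY>0$ everywhere, see \cite{Mue} and, on the torus, \cite{GP}. Hence $\sh$ is
continuous.\medskip

\noindent By \eqref{sigmabar},
$\overline W(\dd t,\dd y)=\bar\sigma^{-1}\int\psi(z)\tW(\dd t,\dd z,\dd y)$ is a space-time white noise
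on $\R_+\times\T_\eps$. Let $G_t$ be the heat kernel of $\T_\eps$, and let $Y^*$ solve
\begin{equation}\label{Ystar}
Y^*(t,y)=P_t\big[\chi(\sh_{\rm in}(\eps^2\cdot))\big](y)
+\eps\bar\sigma\int_0^t\!\!\int G_{t-s}(y-y')\big(1+\beta Y^*(s,y')\big)\overline W(\dd s,\dd y').
\end{equation}
We define $\sh^\eps$ by $Y^*(t,y)=\chi(\sh^\eps(\eps^4t,\eps^2y))$. By the scaling of white noise,
$\sh^\eps$ has the law of $\sh$.

\subsection{Polynomial observables}

\noindent A \emph{state} is a pair $X=(p(y),v(z,y))$ of smooth functions, not necessarily periodic,
such that for some $r,r'$ all the norms $\|X\|_{m,r,r'}$ are finite. Formulas \eqref{Sigma} and
\eqref{B}, with $a=(v,\Psi)$ and $q=p+\partial_ya$, make sense for every state. Set
$$
\bA X=(\partial_y^2p,Av),\qquad\bS w=\big(-\partial_y(w,\Psi),\,w\big).
$$
Then \eqref{eqv} and \eqref{eqh} read
$\dd X=(\bA X+\bS B)\dd t+\eps\int\bS\Sigma_\zeta\,\tW(\dd t,\dd\zeta)$.\medskip

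\noindent Consider a real homogeneous polynomial $F(X)=F[X,\dots,X]$, given by a symmetric $j$-linear
form which may depend on $\eps$. We call it \emph{local} if there is $m$ such that, for all $r$ and
$r'$,
$$
|F[X_1,\dots,X_j]|\le C_{r,r'}\prod_i\|X_i\|_{m,r,r'} .
$$
We call it \emph{bounded} if this holds with $r'=0$. In that case it only needs to be defined on the
states with $r'=0$. A local (or bounded) \emph{observable of order $j$} is a sum
$\sum_i\eps^{2i}F^{(j-2i)}$ of local (or bounded) polynomials, where $F^{(k)}$ has degree $k$. An
observable is \emph{even} if it is invariant under the reflection
$$
(p,v)\longmapsto\big(-p(-y),\,v(z,-y)\big).
$$
An observable defines a function of $y$, namely its value on the translate $X(\cdot,y+\cdot)$.
Conversely, $p$, $V$ and $\sigma_\zeta$ are regarded as functions of the state by evaluation at $y=0$.
With these conventions, $\partial_yF=DF[\partial_yX]$.\medskip

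\noindent By Proposition \ref{rough}, the process $X$ is a semimartingale in Sobolev spaces of any
order on the cylinder, with a polynomial weight in $z$. Bounded observables are continuous
polynomials on such Hilbert spaces. The It\^o formula therefore gives
\begin{equation}\label{ito}
\dd(ZF)=Z(\cG F-\beta\mu F)\,\dd t
+\eps Z\int\big(\beta\sigma_\zeta F+DF[\bS\Sigma_\zeta]\big)\tW(\dd t,\dd\zeta),
\end{equation}
where
$$
\begin{aligned}
\cG F={}&DF[\bA X+\bS B]+\frac{\eps^2}2\int D^2F[\bS\Sigma_\zeta,\bS\Sigma_\zeta]\,\dd\zeta\\
&+\beta\eps^2\int\sigma_\zeta\,DF[\bS\Sigma_\zeta]\,\dd\zeta+\beta(\partial_yp+\beta p^2+V)F .
\end{aligned}
$$
We expand $B$ and $\Sigma_\zeta$ by Taylor's formula, giving weight one to both $X$ and $\eps$. This
defines the terms $V_2,V_3,V_4$ of $V$ and an expansion $\cG=\cG_0+\cG_1+\cG_2+\cdots$, in which
$\cG_i$ raises the order by $i$. As $B$ starts at order $2$, the leading operator is
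$$
\cG_0F=DF[\bA X]+\eps^2\cT F,\qquad
\cT F=\frac12\int D^2F[\bS\Sigma^0_\zeta,\bS\Sigma^0_\zeta]\,\dd\zeta .
$$
Given an integer $m$, we say that a state is \emph{admissible} if
\begin{equation}\label{adm}
\|X\|_{m,2,0}\le2\eta\qquad\text{and}\qquad
\Big|\int_{y_1}^{y_2}p\,\Big|\le\eta|y_1-y_2|^{1/2}\quad\text{for all }y_1,y_2 .
\end{equation}

\begin{lemma}\label{calculus}
(i) The observables $V_2,V_3,V_4$ are local and even. The operators $\cT,\cG_0,\cG_1,\cG_2$ preserve
each of the properties of being local, bounded and even.

(ii) Let $F$ be a bounded observable of order $j\ge2$. If $m$ is large enough, then on admissible
states, for $i=0,1,2$,
$$
|V-V_2-V_3-V_4|\le C\eta^5,\qquad|(\cG-\cG_0-\dots-\cG_i)F|\le C\eta^{j+i+1},\qquad
\int|DF[\bS\Sigma_\zeta]|^2\dd\zeta\le C\eta^{2j-2}.
$$
\end{lemma}
\begin{proof}
We first show that the integrals in $\zeta$ are bounded independently of the size of $\T_\eps$. Let
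$\mathcal B$ be a bilinear form with $|\mathcal B(\varphi,\varphi')|\le\|\varphi\|\,\|\varphi'\|$, for
two of the norms $\|\cdot\|_{m,r,r'}$. Let $\varphi_\zeta$ and $\varphi'_\zeta$ be supported within a
fixed distance of $\zeta+\{0\}\times\eps^{-2}\Z$. We claim that
\begin{equation}\label{signs}
\int_{\R\times\T_\eps}|\mathcal B(\varphi_\zeta,\varphi'_\zeta)|\,\dd\zeta
\le C\sup_\zeta\|\varphi_\zeta\|\,\sup_\zeta\|\varphi'_\zeta\| .
\end{equation}
Take finitely many points $\zeta_i$ of $(\zeta_0+\Z^2)\cap(\R\times[0,\eps^{-2}))$. Let $s_i$ be the
sign of $\mathcal B(\varphi_{\zeta_i},\varphi'_{\zeta_i})$, and let $e_i$ be independent uniform
signs. Then $\sum_i|\mathcal B(\varphi_{\zeta_i},\varphi'_{\zeta_i})|$ is the expectation of
$\mathcal B(\sum e_is_i\varphi_{\zeta_i},\sum e_i\varphi'_{\zeta_i})$. The supports have bounded
overlap, so this is at most the right-hand side of \eqref{signs}. Integrating in
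$\zeta_0\in[0,1)^2$ proves the claim.

The map $\bS$ and the Taylor terms of $B$ and $\Sigma_\zeta$ are built from derivatives, products,
multiplications by smooth functions with bounded derivatives, pairings with $\Psi$, and integrals in
$y$ over intervals of bounded length. They are continuous for the norms $\|\cdot\|_{m,r,r'}$, at the
price of finitely many derivatives and of multiplying $r$ and $r'$ by the degree. The Taylor terms of
$\Sigma_\zeta$ have the support property above, and every integral in $\zeta$ is bilinear in
$\Sigma_\zeta$. Locality and boundedness in (i) now follow from \eqref{signs}. Since $\rho$ is even in
$y$, all these operations commute with the reflection once $y'$ is changed into $-y'$. This gives
evenness.

On an admissible state, $|q|\le C\eta$. Hence $\Sigma_\zeta$ and its Taylor remainders also have the
support property. By (H1), the remainders of $B$ and $\Sigma_\zeta$ after the terms of order $k$ are
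$O(\eta^{k+1})$ in $\|\cdot\|_{m-2,r,0}$ for some $r$. Bounded observables are continuous for every
$r$, so (ii) follows from multilinearity and \eqref{signs}.
\end{proof}

\subsection{Definition of the first two correctors}

\noindent All the correctors are obtained from the linear semigroup
$e^{s\bA}X=(P_sp,e^{sA}v)$. We set
$$
\cI_sF(X)=\int_0^sF(e^{s'\bA}X)\,\dd s' .
$$
Differentiating along the semigroup, we get
\begin{equation}\label{poisson}
F+\cG_0\cI_sF=F(e^{s\bA}X)+\eps^2\cT\cI_sF .
\end{equation}
The operator $\cI_s$ preserves evenness. Two cases will be used.
\begin{itemize}
\item If $F$ is bounded, then so is $s^{-1}\cI_sF$, uniformly in $s$, because $e^{s\bA}$ is uniformly
bounded in the norms with $r'=0$.
\item If $F$ is local and $F(p,0)=0$ for all $p$, then $\cI_\infty F$ is local, and \eqref{poisson}
holds with $s=\infty$ and without its first right-hand term. Indeed, each term of $F(e^{s\bA}X)$ has
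a factor $e^{sA}v$, which decays exponentially by Lemma \ref{linear}, while the norms of $P_sp$ grow
at most polynomially.
\end{itemize}

\begin{proposition}\label{corr2}
There are a local even observable $\Theta_2$ of order $2$ and a constant $\mu_2=O(1)$ such that
$$
V_2+\cG_0\Theta_2=\eps^2\mu_2 .
$$
\end{proposition}
\begin{proof}
Write $V_2=V^{(2)}+\eps^2V^{(0)}$. When $v=0$ we have $B=p^2\Phi''+\eps^2f_1(\Phi)$, so that
$V^{(2)}(p,0)=0$ by \eqref{beta}. Take $\Theta_2=\cI_\infty V^{(2)}$ and $\mu_2=V^{(0)}+\cT\Theta_2$.
\end{proof}

\noindent At the next order, there are terms which do not contain $v$. We treat them with the
following lemma, in which $1$ and $y$ denote the functions $p(y)=1$ and $p(y)=y$.

\begin{lemma}\label{cubic}
Let $\Pi$ be a local even polynomial of degree $3$ which depends only on $p$ and satisfies
$\Pi[1,1,y]=0$. Then $\cI_\infty\Pi$ is bounded, and $\Pi(P_sp)\to0$ as $s\to\infty$ on the states with
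$r'=0$. Moreover, $\cT\cI_\infty\Pi$ extends to an even linear form bounded by $C\|p\|_{m,0,1}$ for
some $m$.
\end{lemma}
\begin{proof}
The reflection multiplies $y^j$ by $(-1)^{j+1}$. Hence $\Pi[y^{j_1},y^{j_2},y^{j_3}]=0$ when
$j_1+j_2+j_3$ is even. By assumption, this quantity therefore vanishes whenever $j_1+j_2+j_3\le2$.

Let $m_0$ be the number of derivatives in the locality bound of $\Pi$, let $m=m_0+3$, and let
$r'\in\{0,1\}$. For $j\le m$,
$$
|\partial^jP_sp(y)|\le C\jb s^{(r'-j)/2}\jb y^{r'}\|p\|_{m,0,r'} .
$$
By Taylor's formula at $y=0$, we can write $P_sp=w_0+w_1+w_2+w_3$, where $w_j$ is a multiple of $y^j$
for $j\le2$, and
$$
\|w_j\|_{m_0,0,4}\le C\jb s^{(r'-j)/2}\|p\|_{m,0,r'},\qquad j=0,1,2,3.
$$
We insert this decomposition in the three arguments of $\Pi$. Only the terms with $j_1+j_2+j_3\ge3$
remain, and so
$$
|\Pi[P_sp_1,P_sp_2,P_sp_3]|\le C\jb s^{(r'-3)/2}\|p_1\|_{m,0,r'}\|p_2\|_{m,0,0}\|p_3\|_{m,0,0}.
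$$
With $r'=0$, this proves the first two assertions.

If an argument is the derivative of a bounded function, the corresponding $w_j$ gain a factor
$\jb s^{-1/2}$. Taking $r'=1$, we obtain
$$
|\Pi[P_sp,P_s\partial_y\varphi,P_s\partial_y\varphi']|
\le C\jb s^{-2}\|p\|_{m,0,1}\|\varphi\|_{m+1,0,0}\|\varphi'\|_{m+1,0,0}.
$$
Now
$$
\cT\cI_\infty\Pi(p)=3\int\!\!\int_0^\infty
\Pi\big[P_sp,\,P_s\partial_y(\Sigma^0_\zeta,\Psi),\,P_s\partial_y(\Sigma^0_\zeta,\Psi)\big]\dd s\,\dd\zeta ,
$$
and the last assertion follows from \eqref{signs}.
\end{proof}

\begin{proposition}\label{corr3}
There are bounded observables $\Theta_3$ and $J$ of order $3$ such that
$$
V_3+\cG_1\Theta_2+\cG_0\Theta_3=\partial_yJ .
$$
\end{proposition}
\begin{proof}
By Lemma \ref{calculus}, $V_3+\cG_1\Theta_2=F^{(3)}+\eps^2F^{(1)}$ is local and even. Let $b$ be the
value of the trilinear form $F^{(3)}$ on the states $(1,0),(1,0),(y,0)$. We decompose
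$$
F^{(3)}=F^v+b\,\partial_y(p^3)+\Pi,\qquad F^v(p,v)=F^{(3)}(p,v)-F^{(3)}(p,0).
$$
The polynomial $\partial_y(p^3)$ is local and even, and its trilinear form equals $1$ on $(1,1,y)$.
Thus Lemma \ref{cubic} applies to $\Pi$. Next, we split the linear form
$$
F^{(1)}+\cT\cI_\infty(F^v+\Pi)=\lambda^v(v)+\lambda^p(p).
$$
Since $\cT\cI_\infty\Pi$ depends only on $p$, the form $\lambda^v$ is local. The form $\lambda^p$ is
bounded by $C\|p\|_{m,0,1}$. It is even, so $\lambda^p(1)=0$. We set
$$
\Theta_3=\cI_\infty(F^v+\Pi+\eps^2\lambda^v),\qquad
J=b\,p^3+\eps^2\lambda^p\Big(y\mapsto\int_0^yp\Big).
$$
Both are bounded, and
$$
\partial_yJ=b\,\partial_y(p^3)+\eps^2\lambda^p\big(p-p(0)\big)=b\,\partial_y(p^3)+\eps^2\lambda^p(p).
$$
By \eqref{poisson}, the right-hand side equals $F^{(3)}+\eps^2F^{(1)}+\cG_0\Theta_3$.
\end{proof}

\subsection{Definition of the third corrector}

\noindent The terms of order $4$ form the bounded observable
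$$
F_4=V_4+\cG_2\Theta_2+\cG_1\Theta_3-\beta\eps^2\mu_2\Theta_2-\beta pJ .
$$
They have the critical size, so it is enough to cancel them approximately.

\begin{proposition}\label{corr4}
There are an observable $\Theta_4$, with $\ell^{-5}\Theta_4$ bounded of order $4$, and a constant
$\mu_4=O(\ell^5)$ such that, for $m$ large enough and on admissible states,
$$
|F_4+\cG_0\Theta_4-\eps^4\mu_4|\le C\eta^4\ell^{-1}.
$$
\end{proposition}
\begin{proof}
Write $F_4=F^{(4)}+\eps^2F^{(2)}+\eps^4F^{(0)}$ and set
$$
H=F^{(2)}+\cT\cI_\ell F^{(4)},\qquad\Theta_4=\cI_\ell F^{(4)}+\eps^2\cI_{\ell^4}H,\qquad
\mu_4=F^{(0)}+\cT\cI_{\ell^4}H .
$$
The quadratic polynomial $\ell^{-1}H$ is bounded, which gives the bounds on $\Theta_4$ and $\mu_4$. By
\eqref{poisson},
$$
F_4+\cG_0\Theta_4-\eps^4\mu_4=F^{(4)}(e^{\ell\bA}X)+\eps^2H(e^{\ell^4\bA}X).
$$
The second condition in \eqref{adm} gives $|\partial^jP_sp|\le C\eta s^{-1/4-j/2}$. With Lemma
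\ref{linear}, it follows that $\|e^{s\bA}X\|_{m,2,0}\le C\eta s^{-1/4}$ for $s\ge1$. The two terms
above are therefore bounded by $C\eta^4\ell^{-1}$ and $C\eps^2\ell\,(\eta/\ell)^2$.
\end{proof}

\noindent We now set
$$
\Theta=\Theta_2+\Theta_3+\Theta_4,\qquad\mu=\eps^2\mu_2+\eps^4\mu_4=O(\eps^2),\qquad c_\eps=c+\mu .
$$
None of these depends on $\sh_{\rm in}$, $T$, $\kappa$ or the integer $m$ in \eqref{adm}. We fix $m$
large enough for the finitely many observables involved and for their first two derivatives in $y$.

\subsection{Equation satisfied by the remainder}

\noindent Define $R$ by
$$
V-\mu+\cG\Theta-\beta\mu\Theta=\partial_yJ+\beta pJ+R .
$$
On admissible states, Lemma \ref{calculus} shows that the left-hand side equals
$$
\big[V_2+\cG_0\Theta_2-\eps^2\mu_2\big]+\big[V_3+\cG_1\Theta_2+\cG_0\Theta_3\big]
+\big[F_4+\cG_0\Theta_4-\eps^4\mu_4\big]+\beta pJ+O(\ell^5\eta^5).
$$
By Propositions \ref{corr2}, \ref{corr3} and \ref{corr4}, we thus have on admissible states
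\begin{equation}\label{sizes}
|R|\le C\eps^{4+1/6-5\kappa},\qquad|J|\le C\eta^3,\qquad
|\Theta|+|\partial_y\Theta|+|\partial_y^2\Theta|\le C\eta^2 .
\end{equation}
Since $\partial_y(ZJ)=Z(\partial_yJ+\beta pJ)$, adding \eqref{eqY} and \eqref{ito} yields
\begin{equation}\label{corrected}
\dd(Y+Z\Theta)=\big(\partial_y^2Y+\partial_y(ZJ)+ZR\big)\dd t
+\eps Z\int\big(\sigma^0_\zeta+\sigma^{\rm loc}_\zeta+\sigma^{\rm rem}_\zeta\big)\tW(\dd t,\dd\zeta),
\end{equation}
where
$$
\sigma^{\rm loc}_\zeta=\sigma_\zeta-\sigma^0_\zeta+\beta\Theta\sigma_\zeta+D\Theta_2[\bS\Sigma_\zeta],
\qquad\sigma^{\rm rem}_\zeta=D(\Theta_3+\Theta_4)[\bS\Sigma_\zeta].
$$
Let the state be periodic and admissible. The observable $\Theta_2$ is local and $\Sigma_\zeta$ is
supported near $\zeta$, so that
$$
\eta|\sigma^0_\zeta(y)|+|\sigma^{\rm loc}_\zeta(y)|
\le C\eta\,\jb{z'}^{-2}\jb{\mathrm{dist}_{\T_\eps}(y,y')}^{-2}.
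$$
By Lemma \ref{calculus}, $\int|\sigma^{\rm rem}_\zeta(y)|^2\dd\zeta\le C\eta^4$. The inequalities of
Young and Minkowski then give, for any function $w$ on $\T_\eps$,
\begin{equation}\label{noises}
\begin{gathered}
\Big\|\int w\sigma^0_\zeta\,\dd y\Big\|_{L^2_\zeta}\le C\|w\|_{L^2},\qquad
\Big\|\int w\sigma^{\rm loc}_\zeta\,\dd y\Big\|_{L^2_\zeta}\le C\eta\|w\|_{L^2},\\
\Big\|\int w\sigma^{\rm rem}_\zeta\,\dd y\Big\|_{L^2_\zeta}\le C\eta^2\|w\|_{L^1}.
\end{gathered}
\end{equation}

\noindent We now stop the process while it is still admissible. Far from the front, the noise may
create large disturbances. We allow for them through the weight
$$
\omega(t,z)=\exp\Big(\gamma\big(|z|-\eps^{-1}(2t_*-t)\big)\Big),\qquad t\le t_* .
$$
It satisfies $\omega\le1$ for $|z|\le T\eps^{-5}$, and $\omega\ge e^{\gamma|z|/2}$ for
$|z|\ge\eps^{-6}$. Fix $M>1+\sup|\sh_{\rm in}|$; from now on constants may depend on $M$. Let $\tau$
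be the largest time in $[0,t_*]$ up to which the following inequalities hold everywhere, for all
$j\le m$:
\begin{align}
&|\partial^jv|\le\eta(1+\omega),\qquad|\partial^jv|\le\eps^{-\kappa}\jb z,\label{stopv}\\
&|\partial^jp|\le\eta,\qquad|h(t,y_1)-h(t,y_2)|\le\eta|y_1-y_2|^{1/2},\label{stopp}\\
&|h-\mu t|\le M.\label{stoph}
\end{align}
By Proposition \ref{rough}, the supremum in space of the ratio of the two sides of each inequality is
a continuous adapted process. At $t=0$ it is less than $1$. Hence $\tau$ is a stopping time, and if
$\tau<t_*$, one of these suprema equals $1$ at time $\tau$.

For $t\le\tau$ the state is admissible, as one sees by using the first bound in \eqref{stopv} for
$|z|\le\eps^{-1}$ and the second one for $|z|\ge\eps^{-1}$. In particular $\tau\le\tau_0$. Moreover,
$Z$ and $1/Z$ are bounded, and $|\partial_yZ|+|\partial^2_yZ|\le C\eta$.\medskip

\noindent The Duhamel formula for \eqref{corrected} reads, for $t\le\tau$,
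\begin{equation}\label{mild}
Y(t)=P_tY(0)+I_0(t)+I_1(t)+\dots+I_5(t).
\end{equation}
Here
$$
\begin{aligned}
I_0&=\eps\int_0^t\!\!\int\mathbf 1_{s\le\tau}P_{t-s}(Z\sigma^0_\zeta)\,\tW(\dd s,\dd\zeta),\\
I_1&=P_t[(Z\Theta)(0)]-(Z\Theta)(t)-\int_0^t\partial_y^2P_{t-s}(Z\Theta)\,\dd s,\\
I_2&=\int_0^t\partial_yP_{t-s}(ZJ)\,\dd s,\qquad I_3=\int_0^tP_{t-s}(ZR)\,\dd s,
\end{aligned}
$$
and $I_4$, $I_5$ are defined like $I_0$, with $\sigma^{\rm loc}$ and $\sigma^{\rm rem}$ in place of
$\sigma^0$. The remainder is $r^\eps=Y-Y^*$. Its equation is the difference of \eqref{mild} and
\eqref{Ystar}.

\subsection{Estimate of the remainder}

\noindent We estimate $r^\eps$ up to time $\tau$, and show that $\tau=t_*$ with high probability.

In each step we first prove a bound at deterministic points, on the event $\{t\le\tau\}$. To pass to
the supremum, we take the maximum over a grid of mesh $\eps^{C}$, with $C$ large, in the region
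$t\le t_*$, $|z|\le\eps^{-6}$. We then compare each point with a neighbouring grid point at an earlier
time, using \eqref{roughest} and the H\"older continuity of $Y^*$. We call this the grid
argument.\medskip

{\em Step 1: The internal modes.} We show that, for every $j$,
\begin{equation}\label{betterv}
\sup_{t\le\tau,\,z,\,y}\frac{|\partial^jv|}{1+\omega}\prec\eps .
\end{equation}
Let $t\le\tau$. Where $\omega\le1$, \eqref{B} gives $|B|\le C\eta^2$. Where $\omega\ge1$ and
$|z|\le\eps^{-6}$, we have $\sup|v|\prec1$ by \eqref{roughest}, so (H1) and \eqref{stopv} give
$\sup|B|/\omega\prec\eta$. Where $|z|\ge\eps^{-6}$, we have $|B|\le C\jb z^C\le\eta\omega$. Altogether,
$$
|B|\le\Lambda(\eta^2+\eta\omega)\qquad\text{with }\Lambda\prec1 .
$$
We use the Duhamel formula for \eqref{eqv}, in which $v(0)=0$. Since
$$
\omega(s,z')\le\omega(t,z)\,e^{\gamma|z-z'|}e^{-\gamma(t-s)/\eps},
$$
the bound \eqref{kernel} gives
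$$
\Big|\int_0^te^{(t-s)A}B\,\dd s\Big|\le C\Lambda\big(\eta^2+\eps\eta\,\omega(t,z)\big).
$$
For the stochastic term, \eqref{roughest} shows that for every $\nu>0$,
$$
\mathbf 1_{s\le\tau}\|\Sigma_\zeta(s,z,y)\|_{L^2_\zeta}
=\mathbf 1_{s\le\tau}\|\rho\|_{L^2}|g(\Phi+v)|\prec\jb z^\nu .
$$
By the Burkholder--Davis--Gundy and Minkowski inequalities and \eqref{kernel}, the stochastic term is
therefore $\prec\eps$ for $|z|\le\eps^{-6}$. With the grid argument, this proves \eqref{betterv} for
$j=0$ in the region $|z|\le\eps^{-6}$. Outside this region, \eqref{betterv} follows directly from
\eqref{roughest}. For $j\ge1$, we apply on unit balls the interpolation inequality
\begin{equation}\label{interp}
\|w\|_{C^j}\le C\|w\|_{C^0}^{1-j/k}\|w\|_{C^k}^{j/k},
\end{equation}
with $k$ arbitrarily large, and bound the last factor by \eqref{roughest}.\medskip

{\em Step 2: The terms of the Duhamel formula.} For $s\le t_*$, the heat kernel of $\T_\eps$ satisfies
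$$
\|\partial^jG_s\|_{L^1}\le Cs^{-j/2},\qquad\|\partial^jG_s\|_{L^2}^2\le Cs^{-j-1/2}.
$$
Let $\delta=\max(1,|y_1-y_2|)$ and $\Gamma_s=G_s(y_1-\cdot)-G_s(y_2-\cdot)$. It follows that
$$
\|\partial^j\Gamma_s\|_{L^1}\le C\delta^{1/2}s^{-j/2-1/4},\qquad
\int_0^{t_*}\|\Gamma_s\|_{L^2}^2\,\dd s\le C\delta .
$$
For $I_1$, we use $|\partial_y^2P_s(Z\Theta)|\le C\eta^2\jb s^{-1}$, whose integral loses only a
logarithm. For $I_2$ and $I_3$ we use \eqref{sizes}. For $I_0$, $I_4$ and $I_5$ we use \eqref{noises}
and the Burkholder--Davis--Gundy inequality. On $\{t\le\tau\}$, we obtain the following bounds in the
sense of $\prec$:
\begin{equation}\label{table}
\begin{array}{c|cccccc}
i&0&1&2&3&4&5\\ \hline
|I_i(t,y)|&1&\eta^2&\eta^3\eps^{-2}&\eps^{1/6-5\kappa}&\eta&\eta^2\eps^{-1}\\[2pt]
\delta^{-1/2}|I_i(t,y_1)-I_i(t,y_2)|&\eps&\eta^2&\eta^3\eps^{-1}&\eps^{7/6-5\kappa}&\eps\eta&\eta^2
\end{array}
\end{equation}

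{\em Step 3: Regularity of the front.} Every entry in the last line of \eqref{table} is at most
$\eps$. By the H\"older continuity of $\sh_{\rm in}$, the increments of $P_tY(0)$ are also
$\prec\eps\delta^{1/2}$. Since $\chi'$ is bounded below on $[-M,M]$, \eqref{mild} and the grid argument
give
$$
\sup_{t\le\tau,\,y_1,y_2}\frac{|h(t,y_1)-h(t,y_2)|}{\max(1,|y_1-y_2|)^{1/2}}\prec\eps .
$$
We apply \eqref{interp} to $h-h(t,y_1)$ on unit intervals and use \eqref{roughest}. This bounds $p$ and
its derivatives, and hence also the increments of $h$ at distances less than $1$. For every $j$,
\begin{equation}\label{betterp}
\sup_{t\le\tau,\,y}|\partial^jp|\prec\eps,\qquad
\sup_{t\le\tau,\,y_1\ne y_2}\frac{|h(t,y_1)-h(t,y_2)|}{|y_1-y_2|^{1/2}}\prec\eps .
\end{equation}

{\em Step 4: Comparison with the limiting equation.} The coefficient $\sigma^0_\zeta(y)$ is a function
of $(z',y-y')$. It has bounded support in $y-y'$, it decays exponentially in $z'$, and its integral in
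$y$ is $\psi(z')$. Therefore
$$
\Big\|\int w\sigma^0_\zeta\,\dd y-\psi(z')w(y')\Big\|_{L^2_\zeta}
\le C\min\big(\|w\|_{L^2},\|\partial_yw\|_{L^2}\big).
$$
We take $w=G_{t-s}(y-\cdot)Z(s)$ and recall that $|\partial_yZ|\le C\eta$. The difference
$$
I_0(t,y)-\eps\bar\sigma\int_0^t\!\!\int\mathbf 1_{s\le\tau}G_{t-s}(y-y')Z(s,y')\,\overline W(\dd s,\dd y')
$$
is then a stochastic integral whose quadratic variation is at most
$$
C\eps^2\int_0^{t_*}\big(\min(s^{-1/2},s^{-3/2})+\eta^2s^{-1/2}\big)\dd s\le C\eta^2 .
$$
We also have $\sup_y|r^\eps(0,y)|\prec\eps$. For $k\ge2$, let
$\phi(t)=\sup_y\|\mathbf 1_{t\le\tau}r^\eps(t,y)\|_{L^k(\Omega)}^2$, which is a bounded function.
Subtracting \eqref{Ystar} from \eqref{mild}, and using $Z=1+\beta Y$ and \eqref{table}, we get
$$
\phi(t)\le C\eps^{2(1/6-5\kappa)}+C\eps^2\int_0^t(t-s)^{-1/2}\phi(s)\,\dd s .
$$
There is no loss in the first term, since the bound on $I_3$ is deterministic and the other
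contributions are smaller by a power of $\eps$. In the variable $\eps^4t\in[0,T]$, the integral kernel
does not depend on $\eps$. Iterating the inequality once and applying Gronwall's lemma, we find
$\phi\le C\eps^{2(1/6-5\kappa)}$. The grid argument then gives
\begin{equation}\label{betterY}
\sup_{t\le\tau,\,y}|r^\eps|\prec\eps^{1/6-5\kappa}.
\end{equation}

{\em Step 5: Conclusion.} By \eqref{roughest}, \eqref{betterv}, \eqref{betterp} and \eqref{betterY},
the following holds with probability tending to $1$: on $[0,\tau]$, the inequalities \eqref{stopv} and
\eqref{stopp} are true with their right-hand sides divided by $2$, and
$|r^\eps|\le\eps^{1/6-6\kappa}$. Suppose in addition that $\sup_{[0,T]\times\T}|\sh^\eps|\le M-1$. Then
$$
|h(t,y)-\mu t-\sh^\eps(\eps^4t,\eps^2y)|\le C\eps^{1/6-6\kappa},\qquad t\le\tau,
$$
so \eqref{stoph} is strict as well. Hence $\tau=t_*$.

Now $\theta=h+a$ with $|a|\le C\eta$. If $|x-c_\eps t|\le\eps^{-4}$, then $z=x-ct-\theta$ satisfies
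$|z|\le T\eps^{-5}$, so that $|v(t,z,y)|\le2\eta$. By \eqref{frame} and the boundedness of $\Phi'$, the
supremum in \eqref{mainest} is at most $C\eps^{1/6-6\kappa}\le\eps^\alpha$. The upper limit of the
probability in \eqref{mainest} is thus at most
$$
\PP\Big(\sup_{[0,T]\times\T}|\sh|>M-1\Big).
$$
Letting $M\to\infty$ proves Theorem \ref{main}.\qed

\section*{Appendix A}

\begin{proof}[Proof of Lemma \ref{linear}]
The operator $L_0$ is sectorial on $C_0(\R)^n$, and its spectrum lies in
$\{-1\}\cup\{\mathrm{Re}\,\lambda\le-\gamma_0\}$. It therefore generates an exponentially stable
analytic semigroup. Since $\Phi'$ and $\Psi$ decay exponentially,
$e^{\pm\gamma z}L_0e^{\mp\gamma z}-L_0$ has norm $O(\gamma)$ from $C^1_0$ to $C_0$. For small $\gamma$,
the two conjugated semigroups are thus exponentially stable, with a rate independent of $\gamma$.
Representing their values at a point by measures, we obtain \eqref{kernel}.

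As $e^{tA}=e^{tL_0}P_t$, it follows that
$$
\|e^{tA}w\|_{0,r,r'}\le C\jb t^{r'/2}e^{-2\gamma t}\|w\|_{0,r,r'} .
$$
The derivative $\partial_y$ commutes with $A$. The commutator $[\partial_z^j,A]$ involves at most $j-1$
derivatives, after an integration by parts in the term of rank one. By induction on $j$ and the
Duhamel formula, the same bound holds for all derivatives, with a higher power of $\jb t$. This gives
the second assertion.

Finally, $L\Phi'=0$ implies $L(z\Phi')=2\Phi''+c\Phi'$. Pairing with $\Psi$ gives \eqref{beta}.
\end{proof}

\section*{Appendix B}

\begin{proof}[Proof of Proposition \ref{rough}]
{\em Step 1: Regularity of $u$.} We claim that $u(t)$ is bounded in
$C^r(\R\times\T_\eps;L^k(\Omega))$ for all $r$ and $k$, uniformly in $t$ and $\eps$. For $r=0$ this is
(H4). Suppose that it holds for some $r$ and all $k$. By (H1) and H\"older's inequality, it holds also
for $f(u)$ and $f_1(u)$, and for $g(u)\rho(\cdot-\zeta)$ regarded as a function with values in
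$L^k(\Omega;L^2_\zeta)$. For functions with values in any Banach space, $e^{s\Delta}$ maps $C^r$ to
$C^{r+1/2}$ with norm at most $Cs^{-1/4}$ for $s\le1$. This bound is square integrable in $s$, and all
the derivatives of $u(0)$ are bounded. The Duhamel formula started at time $\max(t-1,0)$ and the
Burkholder--Davis--Gundy inequality therefore give the claim for $r+1/2$.

Hence $u$ is a strong solution, and the equation gives
$\|\partial^ju(t,x,y)-\partial^ju(s,x,y)\|_{L^k(\Omega)}\le C|t-s|^{1/2}$. By Kolmogorov's criterion,
the $C^{1/4}$ norm of $\partial^ju$ on a unit space-time box has bounded moments of all orders. We sum
the $k$-th moments, with the weight $\jb x^{-\nu k}$, over the boxes which cover
$[0,t_*]\times\R\times\T_\eps$. For $\nu k\ge2$ the sum is $O(\eps^{-6})$. Since $k$ is arbitrary,
\begin{equation}\label{ubound}\tag{B.1}
\sup_{x,y}\ \jb x^{-\nu}\|\partial^ju(\cdot,x,y)\|_{C^{1/4}([0,t_*])}\prec1 .
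\end{equation}

{\em Step 2: The phase.} Equation \eqref{phase} is the semilinear heat equation
$$
\partial_t\theta=\partial_y^2\theta-N(t,y,\theta),\qquad
N(t,y,b)=\big(u(t,\cdot+ct+b,y)-\Phi,\Psi\big).
$$
By \eqref{ubound}, $N$ and each of its derivatives in $(y,b)$ are bounded on $[0,t_*]$ by
$\Lambda\jb{ct+b}^\nu$, for some $\Lambda\prec1$. The nonlinearity is thus smooth and sublinear, and $T$
is arbitrary. There is therefore a unique global solution, which is adapted, smooth in $y$ and $C^1$ in
time. The qualitative statements on $v$ follow from \eqref{frame} and \eqref{ubound}.

With $\nu=1/2$, the maximum principle gives
$\sup|\theta|\le C+Ct_*\Lambda(t_*+\sup|\theta|)^{1/2}$, where the suprema are over
$[0,t_*]\times\T_\eps$. Hence $\sup|ct+\theta|\prec\eps^{-8}$. As $\nu$ can be taken arbitrarily small,
$N$ and its derivatives, evaluated along $\theta$, are uniformly $\prec1$.

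On $[0,\tau_0]$ we have $|q|\le1$ and $(\partial_t-\partial_y^2)q=-\partial_yN-q\,\partial_bN$. The
derivative of order $j$ of the right-hand side is a polynomial in $q,\dots,\partial^jq$ whose
coefficients are $\prec1$. The Duhamel formula on time intervals of length at most one gains one
derivative. By induction, $\sup|\partial^jq|\prec1$ for all $j$, and then
$\sup|\partial^j\partial_t\theta|\prec1$ by the equation. The bound on $v$ in \eqref{roughest} now
follows from \eqref{frame}, \eqref{ubound} and the chain rule.
\end{proof}

\end{document}
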